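# The Gauss map of a nearby Lagrangian and the Kummer–Vandiver conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stable Gauss class of a closed exact Lagrangian $L\subset T^*M$ has finite odd order. Consequently $L\to M$ is always a tangential homotopy equivalence. The primes that can divide this order are exactly the primes at which the Kummer–Vandiver conjecture fails. Thus the Gauss maps of all nearby Lagrangians are null-homotopic if and only if that conjecture is true.

## 1. Introduction

Let $M$ be a closed connected manifold. A *nearby Lagrangian* is a closed connected embedded exact Lagrangian $L\subset T^*M$. Write $\pi:L\to M$ for the projection. Comparing $TL$ with the cotangent fibres gives the *stable Gauss class*
$$g_L\in[L,U/O]=KO^1(L).$$
Two basic open questions are whether $g_L=0$ and, more weakly, whether $TL$ is stably isomorphic to $\pi^*TM$.

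### Previous results

- The map $\pi$ is a simple homotopy equivalence, and $g_L$ vanishes on the 2-skeleton (Abouzaid and Kragh [A, K1, AK]).
- The image of $g_L$ under the delooped $J$-homomorphism is zero (Jin [J]).
- Abouzaid, Courte, Guillermou and Kragh [ACGK], extending [K2], proved that $g_L$ induces zero on homotopy groups. So $g_L=0$ for homotopy spheres. They also showed that $g_L=0$ if and only if $L$ has a generating function of tube type. In June 2026 the general case was described as wide open [Á, §2].
- The class $TL-\pi^*TM$ is killed by 2. So is the normal invariant of $\pi$, by [AACK] and by work of Porcelli and Smith (see [Á]).
- A 2026 manuscript [O] gives a counterexample to the nearby Lagrangian conjecture. That Lagrangian has a generating function, so its Gauss class is zero.

### New results

For an odd prime $p$, let $\zeta=e^{2\pi i/p}$ and let $A$ be the $p$-Sylow subgroup of the class group of $\mathbb Q(\zeta)$. Put $\sigma_a(\zeta)=\zeta^a$, and let $\omega$ be the Teichmüller character. Let $\epsilon_j$ project onto the part of a Galois module where $\sigma_a$ acts by $\omega(a)^j$.

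Let $h_p^+$ be the class number of $\mathbb Q(\zeta+\zeta^{-1})$. The Kummer–Vandiver conjecture says that $p\nmid h_p^+$ for all $p$. Equivalently, $\epsilon_jA=0$ for all even $j$.

**Theorem A.** *For every nearby Lagrangian, $g_L$ has finite odd order. If a prime $p$ divides this order, then $\epsilon_{-n}A\neq0$ for some even $n$ with $0<2n<\dim L$. In particular $p\mid h_p^+$.*

**Theorem B.** *If $p\mid h_p^+$, there is a nearby Lagrangian whose Gauss class has order $p$.*

**Corollary C.** *The following are equivalent.*

1. *Every nearby Lagrangian has null-homotopic stable Gauss map.*
2. *Every nearby Lagrangian has a generating function of tube type.*
3. *The Kummer–Vandiver conjecture holds.*

We do not prove the Kummer–Vandiver conjecture. The next statements are unconditional.

**Corollary D.** *Let $L\subset T^*M$ be a nearby Lagrangian.*

1. *$TL$ is stably isomorphic to $\pi^*TM$, and $L\times D^k$ is diffeomorphic to $M\times D^k$ for large $k$.*
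2. *If $\dim M\le12$, or if $H_*(M;\mathbb Z)$ has no $p$-torsion for any prime $p>2^{31}$, then $g_L=0$.*

Part 2 covers, for example, tori, products of spheres, projective spaces and compact Lie groups.

The result of [ACGK] rests on Bökstedt's theorem [B] that Waldhausen's rigid tube map $\mathrm{rt}:BO\to\mathcal T$ is a rational equivalence. We prove an integral counterpart. Here $\widetilde{\mathcal T}$ is the universal cover, and a subscript $p$ denotes $p$-completion.

**Theorem E.** *The map $\mathrm{rt}:BSO_p\to\widetilde{\mathcal T}_p$ has a left homotopy inverse if and only if $p=2$ or $p\nmid h_p^+$.*

### Method and credits

At odd primes we use a splitting from Blumberg and Mandell's computation of $\pi_*K(\mathbb S)$ [BM]. They linearize to $K(\mathbb Z)$ and split it into Teichmüller eigensummands. To show that a map of Adams summands is an equivalence, they use periodicity to move to $\pi_1$. There the question concerns units, and the $p$-unit $p$ answers it [BM, §4].

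We apply the splitting to the rigid tube map in place of the cyclotomic trace. Restricting to the classifying space of a group of order $p$ brings every relevant eigensummand into $\pi_1$. The unit that appears is $\zeta-1$. Its component in the trivial eigenspace is the unit $p$ of [BM]. Its other even components are the cyclotomic units.

The reduction to circle bundles in §3 follows Igusa's approach to higher torsion [I]. Real higher torsion of tubes is studied in [AIS]. Passing from units to higher K-groups through cyclic groups goes back to Soulé. The exponential rescaling of a homogeneous generating function in §6.3 is an idea from [O], and we prove what we need about it.

## 2. Tubes

A $k$-plane $\xi\subset\mathbb R^m$ determines a *rigid tube* in $\mathbb R^{m+1}$. This is the lower half-space with a standard $k$-handle attached along $S(\xi)$. A *tube* is the image of a rigid tube under a compactly supported isotopy. Stabilizing in $k$ and $m-k$ gives the tube space $\mathcal T$ and the map $\mathrm{rt}:BO\to\mathcal T$.

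Waldhausen [W] constructs a fibre sequence $\mathcal H\to\mathcal T\to BG$ for which the composite $BO\to\mathcal T\to BG$ is the $J$-map. The fibre $\mathcal H$ is the stable $h$-cobordism space of a point. It is simply connected by the theorems of Smale and Cerf, and it has finitely generated homotopy groups [D, WJR]. So $\widetilde{\mathcal T}$ has finite type, and $\mathrm{rt}$ is an isomorphism on $\pi_1$.

The symplectic input to Theorem A is the following.

**Theorem 2.1** ([ACGK, Theorems C and D, and §4]). *There is a homotopy fibre sequence*
$$\Omega(U/O)\simeq\mathbb Z\times BO\xrightarrow{\ \mathrm{id}\times\mathrm{rt}\ }\mathbb Z\times\mathcal T\longrightarrow\mathcal E\longrightarrow U/O,$$
*and the Gauss map of every nearby Lagrangian lifts to $\mathcal E$.*

In the language of [ACGK], $U/O\simeq|B(\mathbb Z,\mathcal Q)|$, where $\mathcal Q$ is the monoid of quadratic forms with eigenvalues $\pm1$. The space $\mathcal E$ is the bar construction for the action of $\mathcal Q$ on stabilized functions of tube type. The lift is given by a twisted generating function of tube type.

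The first map in Theorem 2.1 is bijective on $\pi_0$ and $\pi_1$. Hence $\mathcal E$ is simply connected, and $\pi_2\mathcal E\to\pi_2(U/O)$ is zero. So $\mathcal E\to U/O$ lifts to the 2-connected cover $U'$ of $U/O$. We obtain a fibre sequence of simply connected spaces of finite type
$$BSO\xrightarrow{\ \mathrm{rt}\ }\widetilde{\mathcal T}\xrightarrow{\ q\ }\mathcal E\longrightarrow U'.\tag{2.1}$$

Write $P_N$ for Postnikov truncation. An *$N$-retraction at $p$* is a map $r:\widetilde{\mathcal T}_p\to P_NBSO_p$ such that $r\circ\mathrm{rt}$ is an isomorphism on $\pi_i$ for $i\le N$.

**Lemma 2.2.** *If an $N$-retraction at $p$ exists and $\dim L\le N+1$, then $g_L$ has finite order prime to $p$.*

*Proof.* The sequence (2.1) remains a fibre sequence after $p$-completion. The map
$$(r,q):\widetilde{\mathcal T}_p\to P_NBSO_p\times\mathcal E_p$$
lies over $\mathcal E_p$. On fibres it is $r\circ\mathrm{rt}$, so it is $(N+1)$-connected. Therefore $L\to\mathcal E_p$ lifts through $q$, and the composite $L\to U'_p$ is null.

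The group $[L,U']$ is finitely generated, and $[L,U'_p]=[L,U']\otimes\mathbb Z_p$. So the lift of $g_L$ to $[L,U']$ has finite order prime to $p$. ∎

The map $r$ need not respect any multiplication. We construct it from a torsion invariant.

## 3. Torsion of sphere bundles

### 3.1. The invariant

For a space $X$, let $\mathcal D(X)$ be the ∞-category of compact objects among local systems of chain complexes of abelian groups on $X$. It is covariant in $X$ by left Kan extension. Put $\mathcal D=\mathcal D(*)=\mathrm{Perf}(\mathbb Z)$.

Let $W(X)$ be the cofibre of the unit map $\Sigma^\infty_+X\to K(\mathcal D(X))$, and put $W=W(*)=K(\mathbb Z)/\mathbb S$. We use three standard facts.

- $W$ is simply connected, because $\mathbb S\to K(\mathbb Z)$ is bijective on $\pi_0$ and $\pi_1$.
- $W$ has rational homotopy only in degrees $2n+1$ with $n>0$ even (Borel).
- If $X$ is a torus, the assembly map $X_+\wedge W\to W(X)$ is an equivalence (Bass–Heller–Swan and Quillen).

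Let $X\to B$ be a fibration with homotopy finite fibres $X_b$. There is a coassembly map
$$K\big(\lim\nolimits_B\mathcal D(X_b)\big)\longrightarrow\Gamma_BW(X_b),\tag{3.1}$$
where $\Gamma_B$ denotes the spectrum of sections. The constant local systems $\mathbb Z_{X_b}$ define a point of the source. Let $\chi(X)$ be its image. A *trivialization* of $X$ is a path from $\chi(X)$ to $0$.

Now suppose that $B$ is simply connected. The category $\mathcal D^B=\mathrm{Fun}(B,\mathcal D)$ has a bounded $t$-structure whose heart is the category of finitely generated abelian groups. By the theorem of the heart [Ba], the spectrum $\overline K(B)=K(\mathcal D^B)/\mathbb S$ is equivalent to $W$. So there is a path $\alpha$ in $\overline K(B)$ from $0$ to the family of chain complexes $C_*(X_b)$, and it is unique up to homotopy.

Given a trivialization $\gamma$, push it forward along the maps $X_b\to *$ and concatenate with the coassembly of $\alpha$. This gives a loop in $W^B$, hence a class
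$$\tau(X,\gamma)\in W^{-1}(B).$$
Write $\tau_{\mathbb Q}$ for its image in $\prod_nH^{2n}(B;\pi_{2n+1}W\otimes\mathbb Q)$.

Smooth bundles have preferred trivializations by the Dwyer–Weiss–Williams index theorem [DWW]. We use the linearization of the additive form of that theorem due to Raptis and Steimle. Consider the $d$-dimensional cobordism category of bundles over $B$ of compact smooth manifolds with boundary, equipped with a fibrewise map to $X$. Let $\mathrm{Cob}_d(X/B)$ be the spectrum given by the loop space of its classifying space.

**Theorem 3.1** ([RS, §5]). *Taking chains defines a map $\mathrm{Cob}_d(X/B)\to K(\lim_B\mathcal D(X_b))$. Its composite with (3.1) has a null-homotopy that is natural under pullback in $B$ and under fibrewise maps of $X$.*

A bundle $E\to B$ of compact smooth $d$-manifolds is a morphism $\emptyset\to\emptyset$ for $X=E$. So it acquires a trivialization. For simply connected $B$ we obtain a class $\tau(E)\in W^{-1}(B)$, natural in $B$. Corners are always rounded.

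**Lemma 3.2.** *Suppose $E=E_1\cup_{E_0}E_2$ is split along a bundle of neat hypersurfaces. Then*
$$\tau(E)=\tau(E_1)+\tau(E_2)-\tau(E_0\times[0,1]).$$

*Proof.* Theorem 3.1 with $X=B$ gives a map of spectra
$$\mathrm{Cob}_d(B/B)\to\mathrm{fib}\big(\overline K(B)\to W^B\big).$$
The target has $\pi_0=W^{-1}(B)$. By naturality, the class of $E$ maps to $\tau(E)$.

View $E_1$ and $E_2$ as morphisms $a:\emptyset\to E_0$ and $b:E_0\to\emptyset$. The cylinder on $E_0$, with one end regarded as free boundary, gives morphisms $a'$ and $b'$ with the same sources and targets. The formula is the identity $ba=(ba')(b'a')^{-1}(b'a)$ in the fundamental groupoid. ∎

### 3.2. Reduction to the circle

Let $\lambda$ be the universal complex line bundle over $BS^1$, and put $x=c_1(\lambda)$. Define
$$\theta=\tau(S(\lambda))\in W^{-1}(BS^1).$$
Write its rationalization as $t(x)=\sum_n t_nx^n/n!$, where $n>0$ is even and $t_n\in\pi_{2n+1}W\otimes\mathbb Q$.

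**Lemma 3.3.** *Let $\xi$ and $\nu$ be oriented vector bundles of positive even rank over a simply connected space. Then*
$$\tau_{\mathbb Q}\big(S(\xi)\times D(\nu)\big)=\tfrac12\sum_nt_n\,\mathrm{ch}_n(\xi\otimes\mathbb C).$$

*Proof.* By the splitting principle in the universal case, we may work over $BT$ for a torus $T$ with coordinate characters $\lambda_j$. Put $x_j=c_1(\lambda_j)$. For a set $I$ of indices, put $T^I=\prod_{i\in I}S(\lambda_i)$ and $V_I=\bigoplus_{i\in I}\lambda_i$. We identify $T$-manifolds with their associated bundles over $BT$.

Suppose $I\neq\emptyset$. Two trivializations of $T^I$ differ by an element of $\pi_1\Gamma_{BT}(T^I_+\wedge W)$. Rationally, the pushforward of such an element lies in the image of fibre integration
$$H^{*+|I|}(ET\times_TT^I;\mathbb Q)\to H^*(BT;\mathbb Q).$$
This map is zero. Indeed, it is $H^*(BT;\mathbb Q)$-linear, its source is generated by $1$, and it kills $1$.

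So every smooth bundle that is fibre homotopy equivalent to $T^I$ has rational torsion $\tau_{\mathbb Q}(T^I)$. For $I=\{i\}$ this class is $t(x_i)$. For $|I|\ge2$ it is pulled back from a reduced class on $B(S^1)^{|I|}$ that is invariant under $GL_{|I|}(\mathbb Z)$, by naturality. This group has no invariant polynomials of positive degree, so the class is zero.

For disjoint $I,J$ with $J\neq\emptyset$, and any real representation $\nu$, put
$$X(I,J,\nu)=T^I\times S(V_J)\times D(\nu).$$
We claim that its rational torsion is $\sum_{j\in J}t(x_j)$ if $I=\emptyset$, and zero otherwise. We have just proved this for $|J|=1$.

If $J=J'\sqcup\{j\}$ with $J'\neq\emptyset$, split $S(V_J)$ along $S(V_{J'})\times S(\lambda_j)$. Lemma 3.2 gives
$$\tau X(I,J,\nu)=\tau X(I,J',\nu\oplus\lambda_j)+\tau X(I,\{j\},\nu\oplus V_{J'})-\tau X(I\cup\{j\},J',\nu\oplus\mathbb R).$$
The claim follows by induction on $|J|$. Finally, $\sum_{j\in J}x_j^n/n!=\frac12\mathrm{ch}_n(V_J\otimes_{\mathbb R}\mathbb C)$ for even $n$. ∎

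### 3.3. The circle and the unit $\zeta-1$

Let $p$ be any prime, and let $C\subset S^1$ be the subgroup generated by $g=e^{2\pi i/p}$. Put $R=\mathbb Z[1/p]$. Then
$$\mathrm{Fun}(BC,\mathrm{Perf}\,R)=\mathrm{Perf}\,R[C]=\mathrm{Perf}\,R\times\mathrm{Perf}\,R[\zeta].$$
The first factor consists of the constant families. Projection to the second factor gives an exact functor $\mathcal D^{BC}\to\mathrm{Perf}\,R[\zeta]$.

**Lemma 3.4.** *The restriction $\theta|_{BC}$ is the image of a class $u\in K_1(\mathcal D^{BC})$ that maps to $\pm(\zeta-1)^{\pm1}$ in $K_1(R[\zeta])$.*

*Proof.* Over $BC$, trivializations of the circle bundle are paths in
$$W(S^1)^{hC}\simeq(S^1_+\wedge W)^{hC}.$$
The circle has one free $C$-cell in each of dimensions 0 and 1. So this spectrum is an extension of $\Sigma W$ by $W$, and it is simply connected. Hence all trivializations over $BC$ are homotopic, and we may compute with any one of them.

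The cell structure gives a cofibre sequence $F\to F\to\mathbb Z_{S^1}$ in $\mathcal D(S^1)^{hC}$. Here $F$ is the pushforward of $\mathbb Z$ along the orbit $C\to S^1$. Additivity gives a path from $[\mathbb Z_{S^1}]$ to $[F]-[F]=0$, which is a trivialization. Its pushforward comes from the path in $K(\mathcal D^{BC})$ associated with
$$\mathbb Z[C]\xrightarrow{\ g-1\ }\mathbb Z[C]\longrightarrow C_*(S^1).$$

For $\alpha$, take the path in $K(\mathcal D^{BS^1})$ associated with the Postnikov sequence $\mathbb Z[1]\to C_*(S^1)\to\mathbb Z$. The two paths form a loop $u$ in $K(\mathcal D^{BC})$ whose image is $\theta|_{BC}$.

The functor to $\mathrm{Perf}\,R[\zeta]$ kills the whole Postnikov sequence. So it carries $u$ to the class of the automorphism $\zeta-1$, up to sign conventions. ∎

## 4. The eigensplitting

Call an even integer $n>0$ *good for $p$* if $p=2$, or if $p$ is odd and $\epsilon_{-n}A=0$.

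**Proposition 4.1.** *For each prime $p$ there is a map of spectra $\phi:W\to\Sigma KO_p$ with the following property. Put $f=\phi(\theta)\in\widetilde{KO}{}^0_p(BS^1)$, and write*
$$\mathrm{ch}(f\otimes\mathbb C)=2\sum_{n>0\text{ even}}\mu_n\frac{x^n}{n!}.$$
*Then $\mu_n\in\mathbb Z_p^\times$ for every good $n$.*

*Proof.* Put $\mathcal K=L_{K(1)}K(\mathbb Z)\simeq L_{K(1)}K(R)$. We construct a map $\phi_0:\mathcal K\to\Sigma KO_p$. Since $\pi_0\Sigma KO_p=0$, its restriction to $K(\mathbb Z)$ factors through some map $\phi$ on $W$. The class $f$ is reduced because $\pi_1W=0$.

For $\mathbb Z[1/p]$-linear categories, $K(1)$-local K-theory commutes with homotopy fixed points of finite $p$-groups [CMNN, Theorem C]. So coassembly is an equivalence $L_{K(1)}K(R[C])\simeq\mathcal K^{BC}$. Dividing out the constant families gives
$$\widetilde{\mathcal K}^{-1}(BC)\cong\pi_1L_{K(1)}K(R[\zeta])\cong R[\zeta]^\times\otimes\mathbb Z_p=:\mathcal U.\tag{4.1}$$
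For odd $p$, the second isomorphism follows from Thomason's descent spectral sequence [T] and Kummer theory. For $p=2$ it follows from the description of $K(R)_2$ recalled below. By Lemma 3.4,
$$f|_{BC}=\phi_0\big(\pm(\zeta-1)^{\pm1}\big).\tag{4.2}$$

**Odd primes.** Let $\mathbb L$ be the periodic $p$-complete Adams summand. Then $\Sigma^{2n}\mathbb L$ is the summand of $KU_p$ on which $\psi^{\omega(a)}$ acts by $\omega(a)^n$. The spectrum $KO_p$ is the sum of these summands over even $n$ modulo $p-1$.

We use the splitting
$$\mathcal K\simeq L_{K(1)}\mathbb S\vee Y_0\vee\dots\vee Y_{p-2}$$
of [BM, §2], which is based on [DM]. Indices are read modulo $p-1$. We need the following property:

> If $n$ is even and $\epsilon_{-n}A=0$, then $Y_{n+1}\simeq\Sigma^{2n+1}\mathbb L$.

Indeed, the corresponding eigenspace of the Iwasawa module of class groups vanishes by Nakayama's lemma. The Dwyer–Mitchell exact sequence in [BM, §2] then makes $\mathbb L^{2n+1}Y_{n+1}$ free of rank one over $\mathbb L^0\mathbb L$, which gives the equivalence.

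Let $\phi_0$ be the sum, over good residue classes $n$, of the maps
$$\mathcal K\to Y_{n+1}\simeq\Sigma^{2n+1}\mathbb L\to\Sigma KO_p.$$

Fix a good $n$. Let $[a]$ be the automorphism $g\mapsto g^a$ of $C$. The group $\widetilde{KU}{}^0_p(BC)$ has basis $\{\lambda^a-1\}_{a\in\mathbb F_p^\times}$, and $[a]^*=\psi^{\omega(a)}$ on it. So $\widetilde Y_{n+1}^{-1}(BC)$ is its $\omega^n$-eigenspace, which is free of rank one.

On $\mathcal U$, the map $[a]^*$ is restriction of scalars along $\sigma_a$, so it acts as $\sigma_a^{-1}$. The split surjection $\mathcal U\to\widetilde Y_{n+1}^{-1}(BC)$ therefore factors through $\epsilon_{-n}\mathcal U$.

We claim that $\epsilon_{-n}(\zeta-1)$ generates $\epsilon_{-n}\mathcal U$.

- If $(p-1)\mid n$, this eigenspace is $R^\times\otimes\mathbb Z_p$. It is generated by $p$, which is the norm of $\zeta-1$.
- Otherwise it is an eigenspace of $\mathbb Z[\zeta]^\times\otimes\mathbb Z_p$. The element $\epsilon_{-n}(\zeta-1)$ generates the cyclotomic units in it. Their index is $|\epsilon_{-n}A|=1$, by Mazur and Wiles ([MW]; see [Wa, Chapter 15]).

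By (4.2), the $\omega^n$-component of $f|_{BC}$ is thus a generator.

Define $\ell_n:\widetilde{KU}{}^0_p(BC)\to\mathbb F_p$ by $\lambda^a-1\mapsto a^n$. This surjection kills all the other eigenspaces, so $\ell_n(f|_{BC})\neq0$.

Write $f\otimes\mathbb C=F(\lambda)\in\mathbb Z_p[[\lambda-1]]$ and put $D=\lambda\,d/d\lambda$. Then $2\mu_n=(D^nF)(1)$. The derivation $D$ preserves the ideal $(p,\lambda^p-1)$, and $D^n\lambda^a=a^n\lambda^a$. Hence
$$2\mu_n\equiv\ell_n(f|_{BC})\not\equiv0\pmod p.$$

**The prime 2.** All spectra are now 2-complete. The spectrum $K(\mathbb Z[1/2])$ is the homotopy pullback $ko\times_{ku}K(\mathbb F_3)$ of complexification $c$ and the Brauer lift [B, DF, RW]. It follows that $K(\mathbb Z[1/2])$ is the connective cover of
$$\mathcal K\simeq\mathrm{fib}\big(KO\xrightarrow{\ \psi^3-1\ }KO\xrightarrow{\ c\ }KU\big).$$
Put $J=\mathrm{fib}(\psi^3-1:KO\to KO)$. The fibre of $c$ is $\Sigma KO$. So there is a fibre sequence
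$$J\to\mathcal K\xrightarrow{\ \phi_0\ }\Sigma KO,$$
in which the first map commutes with the maps to $KO$.

The cokernel of $\phi_0:\mathcal U\to\widetilde{KO}{}^0(BC)\cong\mathbb Z_2$ is the kernel of $\widetilde J^0(BC)\to\widetilde{\mathcal K}^0(BC)$. It lies in the kernel of $\widetilde J^0(BC)\to\widetilde{KO}{}^0(BC)$. The latter is a quotient of $\widetilde{KO}{}^{-1}(BC)=\mathbb Z/2$. So the image of $\phi_0$ has index at most 2.

The unit $\zeta-1=-2$ generates $\mathcal U$ modulo torsion. By (4.2), $f|_{BC}$ is therefore not divisible by 4.

We have $KO^0(BS^1)=\mathbb Z_2[[y]]$ with $y=\lambda_{\mathbb R}-2$. Write $f=\sum_{k\ge1}c_ky^k$. On $BC$, the class $y$ is twice the reduced sign representation. So $y^k|_{BC}$ is divisible by 4 for $k\ge2$. Hence $c_1=\mu_2$ is odd.

Modulo any fixed power of $y$, the class $f\otimes\mathbb C$ is a finite sum $\sum_a b_a(\lambda^a+\lambda^{-a}-2)$ with $b_a\in\mathbb Z_2$. So for every even $n>0$,
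$$\mu_n=\sum_ab_aa^n\equiv\sum_ab_aa^2=\mu_2\equiv1\pmod2.\qquad∎$$

Applying $\phi$ to Lemma 3.3 gives, for even $n>0$,
$$\mathrm{ch}_n\big(\phi\tau(S(\xi)\times D(\nu))\otimes\mathbb C\big)=\mu_n\,\mathrm{ch}_n(\xi\otimes\mathbb C).\tag{4.3}$$

## 5. Proof of Theorem A

**Proposition 5.1.** *If every even $n$ with $0<2n\le N$ is good for $p$, then an $N$-retraction at $p$ exists.*

*Proof.* Both $BSO$ and $\widetilde{\mathcal T}$ have finite type. Choose finite simply connected complexes $B_0\subset B$, with compatible $(N+5)$-connected maps $B_0\to BSO$ and $B\to\widetilde{\mathcal T}$.

By compactness, the second map comes from a family of tubes of index $k$ in $\mathbb R^{m+1}$. After stabilizing, we may assume that $k$ and $m-k$ are odd. We may also assume that over $B_0$ the family is isotopic to the rigid family of a subbundle $\xi\subset B_0\times\mathbb R^m$ representing $B_0\to BSO$.

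Intersect the tubes with a large ball. This gives a bundle $E\to B$ of compact manifolds. A truncated rigid tube is the union of two copies of $D(\xi)\times D(\xi^\perp\oplus\mathbb R)$ along $S(\xi)\times D(\xi^\perp\oplus\mathbb R)$. Hence
$$E|_{B_0}\cong S(\xi\oplus\mathbb R)\times D(\xi^\perp\oplus\mathbb R).$$

The reduced class $\phi\tau(E)$ defines a map $B\to BSO_p$. By the connectivity of $B\to\widetilde{\mathcal T}$, it induces $r:\widetilde{\mathcal T}_p\to P_NBSO_p$.

Apply (4.3) to spheres mapping to $B_0$. For even $n$, it shows that $r\circ\mathrm{rt}$ multiplies $\pi_{2n}BSO_p=\mathbb Z_p$ by the unit $\mu_n$. For odd $p$ there are no other homotopy groups.

Let $p=2$. For $j\ge1$, the groups $\pi_{8j+1}$ and $\pi_{8j+2}$ are generated by composing a generator of $\pi_{8j}$ with $\eta$ and $\eta^2$. So $r\circ\mathrm{rt}$ is bijective on them, in degrees at most $N$.

For $\pi_2$, use the map $\mathbb{CP}^2\to B_0$ classifying $y$. The group $\widetilde{KO}{}^0(\mathbb{CP}^2)=\mathbb Zy$ is detected by $\mathrm{ch}_2$. So (4.3) shows that $y$ is sent to $\mu_2y$. Since $\mu_2$ is odd and $y|_{S^2}$ generates $\pi_2BSO$, the map is bijective on $\pi_2$. ∎

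*Proof of Theorem A.* Apply Proposition 5.1 and Lemma 2.2 with $N=\dim L-1$. Every even $n>0$ is good for 2, so $g_L$ has finite odd order. An odd prime can divide this order only if some even $n$ with $0<2n<\dim L$ is not good for it. ∎

*Proof of Corollary D.* (1) The map $U/O\to BO$ classifying the tautological bundle respects direct sums. It sends $g_L$ to $TL-\pi^*TM$, so this class has odd order. The class is also killed by 2, because $TL\otimes\mathbb C\cong\pi^*TM\otimes\mathbb C$. Hence it is zero. Since $\pi$ is a simple homotopy equivalence [AK], the diffeomorphism follows from Mazur's stable equivalence theorem [Ma].

(2) We have $K_4(\mathbb Z)=K_8(\mathbb Z)=0$ [R, DEKM]. By [Ku], this implies that $n=2$ and $n=4$ are good for every prime. This settles dimensions at most 12.

In general, any prime $p$ dividing the order of $g_L$ exceeds $2^{31}$, because the Kummer–Vandiver conjecture holds below that bound [HHO]. Suppose $H_*(M;\mathbb Z)\cong H_*(L;\mathbb Z)$ has no $p$-torsion. Then the Atiyah–Hirzebruch spectral sequence for $KO^*(L)_{(p)}$ collapses, so $KO^1(L)$ has no $p$-torsion. ∎

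## 6. Proof of Theorem B

Assume $p\mid h_p^+$, so that $p\ge5$. We first find two distinct stable vector bundles whose families of tubes are isotopic. We then turn the isotopy into a Lagrangian. This section does not use §§3–5.

Let $P$ be the $(2p-6)$-skeleton of the infinite lens space $BC$, with one cell in each dimension. For a $C$-space $Z$, write $Z_P$ for the associated bundle over $P$.

The reduced homology of $P$ is killed by $p$. The endomorphism spectrum of $\Sigma^\infty P$ therefore has homology killed by $p$. Its cells have dimension at least $7-2p$. The stable stems $\pi_i^s$ have order prime to $p$ for $0<i<2p-3$. So $\pi_0$ of this spectrum equals its $H_0$, and
$$p\cdot\mathrm{id}_{\Sigma^kP}\simeq0\quad\text{for large }k.\tag{6.1}$$
In particular, $p$ kills $\widetilde{KO}{}^0(P)$.

### 6.1. Two representations

**Lemma 6.1.** *There are complex representations $V,V'$ of $C$, of the same arbitrarily large dimension and without trivial summands, such that:*

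1. *there is a homotopy equivalence $S(V)/C\to S(V')/C$ inducing the identity of $C$, whose Whitehead torsion lies in $p\,\mathrm{Wh}(C)$;*
2. *the class $V_P-V'_P\in\widetilde{KO}{}^0(P)$ has order $p$.*

*Proof.* Let $\mathsf E$ be the free abelian group $\mathbb Z[\zeta]^\times/\pm\zeta^{\mathbb Z}$. By Kummer's index formula [Wa, Theorem 8.2], the units $(\zeta^a-1)/(\zeta-1)$ with $1<a<p/2$ form a basis of a subgroup of index $h_p^+$.

Since $p\mid h_p^+$, there are integers $n_a$, for $1\le a<p/2$, such that
$$\varepsilon=\prod_a(\zeta^a-1)^{n_a}$$
is a $p$-th power in $\mathsf E$. They have sum zero and are not all divisible by $p$. Multiplying them by $p-1$, we may assume that $\prod a^{n_a}\equiv1\pmod p$.

Choose $V,V'$ with $V-V'=\sum n_a\lambda^{1/a}$, where exponents are read modulo $p$. Adding common summands makes the dimension as large as we like.

The products of the weights of $V$ and $V'$ agree modulo $p$. So there is a homotopy equivalence of lens spaces inducing the identity of $C$. By the formula for the Reidemeister torsion of lens spaces [Mi, §12], its Whitehead torsion maps to $\varepsilon^{\pm1}\in\mathsf E$.

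The group $\mathrm{Wh}(C)=\mathbb Z[C]^\times/\pm C$ embeds in $\mathsf E$. Its image consists of the units congruent to $\pm1$ modulo $\zeta-1$, so its index is prime to $p$. This proves (1).

For even $k$ with $2\le k\le p-3$, the $k$-th power sum of the Chern roots of $(V_P-V'_P)\otimes_{\mathbb R}\mathbb C$ is
$$2\Big(\sum_an_aa^{-k}\Big)x^k\in H^{2k}(P;\mathbb F_p)=\mathbb F_p\,x^k.$$
Suppose these classes all vanish. We also have $\sum n_a=0$, and the residues $a^{-2}$ are distinct. Vandermonde's determinant then gives $n_a\equiv0\pmod p$ for all $a$, a contradiction. With (6.1), this proves (2). ∎

### 6.2. An isotopy

Take $\dim V$ large compared with $\dim P$, and put $\mathbb V=(V\oplus V')^{\oplus p}$. By (6.1), the real bundle $\mathbb V_P$ is stably trivial, hence trivial. Fix an isometry $\mathbb V_P\cong P\times\mathbb R^N$.

Let $Q$ and $Q'$ be the quadratic forms on $\mathbb V$ with eigenvalues $\pm1$ and negative eigenspaces $V$ and $V'$. Put
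$$U=\{Q\le0\}\cap S(\mathbb V),\qquad U'=\{Q'\le0\}\cap S(\mathbb V).$$
These are tubular neighbourhoods of $S(V)$ and $S(V')$.

**Lemma 6.2.** *The families of domains $U_P$ and $U'_P$ in $P\times S^{N-1}$ are fibrewise isotopic.*

*Proof.* **Step 1: an $h$-cobordism.** The inclusion $S(V)/C\to S(\mathbb V)/C$ is homotopic to the composite through $S(V')/C$ given by Lemma 6.1. This holds because the two maps agree on $\pi_1$ and $S(\mathbb V)$ is highly connected.

By general position, an isotopy moves $U/C$ into the interior of $U'/C$, with the inclusion representing the given homotopy equivalence. The isotopy lifts to an equivariant one, so it induces a fibrewise isotopy over $P$.

Put $Z=\partial U\cong S(V)\times S(V^\perp)$. The region $X$ between $U/C$ and $U'/C$ is an $h$-cobordism on $Z/C$. By excision, its torsion is $p\kappa$ for some $\kappa\in\mathrm{Wh}(C)$. It suffices to show that the bundle $\widetilde X_P$ is a product relative to $Z_P$. Sliding along that product then gives the isotopy.

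**Step 2: a bundle of discs.** Split $V^\perp=V_1\oplus V_2$ into subrepresentations of dimension at least $\dim V$. Then $Z$ contains an invariant collar $Z'\times[0,1]$, where
$$Z'=S(V)\times S(V_1)\times S(V_2).$$
Put $e=\dim Z'$. The manifold $Z'$ is highly connected, and $TZ'\oplus\mathbb R^3\cong Z'\times\mathbb V$ equivariantly. So $Z'_P$ has a section, along which the vertical tangent bundle is trivial. This gives a fibrewise embedding $P\times D^e\subset Z'_P$.

Embed a three-dimensional lens space $S^3/C$ in $Z'/C$, inducing the identity of $C$. The spaces of embeddings of $S^3$ in $Z'$ and in $D^e$ are both $(\dim P)$-connected, by general position. Hence $S^3_P\subset Z'_P$ is fibrewise isotopic into the interior of $P\times D^e$.

By isotopy extension, we may choose $P\times D^e$ to contain $S^3_P$ in its interior. It then contains $\widetilde\Sigma_P$, for a thin closed tubular neighbourhood $\Sigma$ of the lens space.

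**Step 3: cancellation.** Choose an $h$-cobordism $X'$ on $\Sigma\times[0,1]$ with torsion $\kappa$ that is a product near the boundary. Place $p$ copies side by side in the $[0,1]$-direction, and extend by the product over the rest of $Z/C$. The result has torsion $p\kappa$. By the $s$-cobordism theorem, it is diffeomorphic to $X$ relative to $Z/C$.

Let $H$ be the classifying space of $h$-cobordisms on $D^e\times[0,1]$ that are trivialized near the boundary. The bundle $\widetilde X'_P$, extended by the product, defines a class $c\in[P,H]$. The bundle $\widetilde X_P$ is a product outside $P\times D^e\times[0,1]$. Inside, it is classified by $p\cdot c$, where addition is juxtaposition.

The space $H$ is connected, by the $h$-cobordism theorem. Juxtaposition makes it an algebra over the little $(e+1)$-cubes, so it is an $(e+1)$-fold loop space. Thus (6.1) gives $p\cdot c=0$. ∎

### 6.3. The Lagrangian

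Choose a closed connected manifold $B$ with maps $P\to B\to P$ whose composite is homotopic to the identity. The double of a regular neighbourhood of a simplicial model of $P$ will do. Pull everything back to $B$. The class $V_B-V'_B$ still has order $p$.

The defining functions of a smooth domain form a convex set. So Lemma 6.2 gives a smooth family of functions on $S^{N-1}$, indexed by $(b,t)\in B\times[0,1]$, each having 0 as a regular value. We arrange that the family equals $Q_b$ for $t\le\frac13$ and $Q'_b$ for $t\ge\frac23$.

Extend these functions to functions $q_{b,t}$ on $\mathbb R^N$ that are positively homogeneous of degree two. Euler's identity $\langle\nabla q(w),w\rangle=2q(w)$ and the regularity of 0 show that $\nabla q_{b,t}(w)\neq0$ for $w\neq0$.

Put
$$M=B\times(\mathbb R/2\mathbb Z)\times S^{N-1},$$
with coordinates $(b,t,v)$. Cover it by $M_1=\{t\notin[\frac13,\frac23]\}$ and $M_2=\{0<t<1\}$. Choose a smooth function $\rho$ on $\mathbb R/2\mathbb Z$ with $\rho(t)=t$ on $[0,1]$. For $K>0$, define
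$$F(b,t,v;w)=e^{K\rho(t)}\big(q_{b,t}(w)-\langle v,w\rangle\big)$$
on $M_2\times(\mathbb R^N\setminus0)$.

The fibre-critical equation is $\nabla q_{b,t}(w)=v$. It is cut out transversely: varying $v$ spans $v^\perp$, and varying $w$ radially gives $v$. For fixed $(b,t)$, each ray in $\mathbb R^N$ contains exactly one $w$ with $|\nabla q_{b,t}(w)|=1$. So the solutions $(v,w)$ form a sphere.

For $t<\frac13$ there is one critical point over each $v$, with critical value $-\frac14e^{K\rho}Q_b(v)$. For $t>\frac23$ the same holds with $Q'_b$. Choose a smooth function $f_1$ on $M_1$ that equals $-\frac14Q_b(v)$ and $-\frac14Q'_b(v)$ on these two regions.

The graph of $d(e^{K\rho}f_1)$ then glues to the immersion generated by $F$, and the primitives agree. We obtain an exact Lagrangian immersion $L\to T^*M$. The manifold $L$ is a sphere bundle over $B\times S^1$, so it is closed and connected.

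**Lemma 6.3.** *For large $K$, this immersion is an embedding.*

*Proof.* Over $M_1$ it is a graph. Over $M_2$, a critical point satisfies $\langle v,w\rangle=2q(w)$, where $q=q_{b,t}$. The $v$- and $t$-components of its covector are therefore
$$-e^{Kt}\big(w-2q(w)v\big)\qquad\text{and}\qquad e^{Kt}\big(\partial_tq(w)-Kq(w)\big).$$

All critical points lie in a ball that does not depend on $K$. On this ball the functions $\partial_tq_{b,t}$ have a common Lipschitz constant $\Lambda$, since they are homogeneous of degree two.

Suppose that critical points $w,w'$ over the same $(b,t,v)$ give the same covector. The first component gives $|w-w'|=2|q(w)-q(w')|$. The second then gives
$$\tfrac K2|w-w'|=|\partial_tq(w)-\partial_tq(w')|\le\Lambda|w-w'|.$$
So $w=w'$ once $K>2\Lambda$. ∎

It remains to compute $g_L$. Over $M_2$, translate $w$ by a smooth function that equals the critical point over $M_1\cap M_2$. Then rescale $w$ by $e^{-K\rho/2}$. On the two components of $M_1\cap M_2$, the function $F$ becomes
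$$e^{K\rho}f_1+Q_b(w)\qquad\text{and}\qquad e^{K\rho}f_1+Q'_b(w).$$
So $(e^{K\rho}f_1,F)$ is a twisted generating function in the sense of [ACGK, §2], with transition forms $Q$ and $Q'$.

By the twisted Giroux–Latour theorem [ACGK, §2], we have $g_L=\pi^*h$, where $h:M\to|B(\mathbb Z,\mathcal Q)|\simeq U/O$ classifies the transition forms. For fixed $b$, the map $h$ sends the $t$-circle to the loop that goes out along $Q_b$ and returns along $Q'_b$. Under $\Omega(U/O)\simeq\mathbb Z\times BO$, this family of loops is the difference of the negative eigenbundles, up to sign. Hence
$$h=\pm(V_B-V'_B)\times[S^1]\in KO^1(M),$$
where $[S^1]$ generates $\widetilde{KO}{}^1(S^1)$.

This class has order $p$. Since $\pi$ is a homotopy equivalence [A, K1], so does $g_L$. This proves Theorem B. ∎

## 7. The equivalences

*Proof of Corollary C.* Statements 1 and 3 are equivalent by Theorems A and B. Statements 1 and 2 are equivalent by [ACGK]. ∎

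*Proof of Theorem E.* Suppose $p=2$ or $p\nmid h_p^+$. By Proposition 5.1, an $N$-retraction exists for every $N$. Composing with a self-equivalence of the target, we may assume that it restricts to the canonical map $BSO_p\to P_NBSO_p$.

The classes with this restriction form a nonempty coset in the finitely generated $\mathbb Z_p$-module $[\widetilde{\mathcal T},P_NBSO_p]$. These cosets are compact, so their inverse limit is nonempty. An element of the limit gives a map $r:\widetilde{\mathcal T}_p\to BSO_p$ for which $r\circ\mathrm{rt}$ is an equivalence. Hence $\mathrm{rt}$ has a left homotopy inverse.

Conversely, suppose a left inverse exists. By Lemma 2.2, every Gauss class has order prime to $p$. For odd $p$, Theorem B then gives $p\nmid h_p^+$. ∎
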